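\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

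\title[Growth of the diameter--eigenvalue constant]{The optimal exponent in the diameter--eigenvalue inequality for compact homogeneous manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact homogeneous Riemannian manifold of dimension $n\geq2$ satisfies $\lambda_1\operatorname{diam}^2\leq Cn^2\log^6n$, where $C$ is an absolute constant. Thus Cheng's inequality for non-negative Ricci curvature remains true, up to a logarithmic factor, when curvature is replaced by homogeneity. We also show that the exponent $2$ is attained on every compact connected Lie group $G$: the best constant in the conjecture of Eldredge, Gordina and Saloff-Coste equals $(\dim G)^{2+o(1)}$, uniformly in $G$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n$. The product of the first positive Laplace eigenvalue $\lambda_1(M,g)$ and the square of the diameter is invariant under scaling. Li~\cite{Li} showed that it is at least $\pi^2/4$ when $(M,g)$ is homogeneous (see also \cite{JL}). In the other direction, Cheng~\cite{Cheng} proved that
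\begin{equation}\label{eq:Cheng}
\lambda_1(M,g)\diam(M,g)^2\leq 2n(n+4)
\end{equation}
when the Ricci curvature is non-negative. For flat tori this is a transference inequality between a lattice and its dual (compare \cite{Ban}), and the order $n^2$ cannot be improved.

Homogeneous metrics of a given diameter have no uniform lower Ricci bound, even on $\SU(2)$, so Cheng's theorem does not apply to them. For a compact connected Lie group $G$, we set
\[
\Theta(G)=\sup\{\lambda_1(G,g)\diam(G,g)^2: g\text{ is a left-invariant metric on }G\}.
\]

\begin{conjecture}[Eldredge, Gordina, Saloff-Coste \cite{EGS}]\label{conj}
$\Theta(G)$ is finite for every compact connected Lie group $G$.
\end{conjecture}

Tori, $\SU(2)$ and $\SO(3)$ were treated in \cite{EGS}. Lauret obtained bounds for large families of left-invariant metrics in \cite{La-nat,La-groups}. In \cite{La-hom} he posed the same problem for homogeneous spaces $G/K$, and solved it for $G$ semisimple with multiplicity-free isotropy representation, and for the homogeneous metrics on simply connected compact rank one symmetric spaces. His constants depend on $(G,K)$ and are not explicit. Uniform volume doubling, which implies bounds of this kind, was proved for quotients of $\SU(2)\times\R^k$ in \cite{EGS2} and for a class of homogeneous spaces in \cite{Souris}; see \cite{EGS3} for a recent account of that problem.

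The comparison with \eqref{eq:Cheng} leads to a stronger question.

\begin{question}
Does Cheng's inequality hold for homogeneous manifolds with the same growth in the dimension? How large is $\Theta(G)$?
\end{question}

Our first result answers the first part up to a logarithmic factor.

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that every compact connected homogeneous Riemannian manifold $(M,g)$ of dimension $n\geq2$ satisfies
\[
\lambda_1(M,g)\leq \frac{C\,n^2\log^6 n}{\diam(M,g)^2}.
\]
\end{theorem}

In particular Conjecture~\ref{conj} holds, and \cite[Question~1.2]{La-hom} has an affirmative answer. The bound involves only the dimension of $M$, although the isometry group can have dimension of order $n^2$.

Flat tori show that the exponent $2$ is optimal. One might expect a smaller exponent for semisimple groups, because their Killing metrics satisfy $\lambda_1\diam^2\leq4\pi^2n$. Our second result shows that the exponent is the same for all groups.

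\begin{theorem}\label{thm:groups}
There is an absolute constant $C$ such that every compact connected Lie group $G$ of dimension $n\geq3$ satisfies
\[
n^2\,e^{-C\sqrt{\log n\,\log\log n}}\leq\Theta(G)\leq C\,n^2\log^6n .
\]
In particular, $\Theta(G)=n^{2+o(1)}$ as $n\to\infty$, uniformly in $G$.
\end{theorem}

We now describe the proof of Theorem~\ref{thm:upper}, ignoring logarithms and assuming $\lambda_1=1$. It suffices to find a probability measure whose entropy relative to the volume, and whose mean distance from a point, are both of order $n$. During a time $t$, the heat flow increases the mean distance by at most $\sqrt{tH}$, where $H$ is the initial entropy. We interrupt the flow with random isometries of very small displacement. Each interruption smooths the measure in $d$ directions at scale $e^{-d}$, and the flow then reorients these directions. After a time $n/d$ the entropy is at most $nd$. Starting from entropy $2nd$, this costs a distance $\sqrt{(n/d)\cdot 2nd}$, which is of order $n$ for every $d$. We let $d$ decrease through the powers of two. The unknown diameter enters these estimates only through its logarithm, so it can be absorbed at the end.

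\begin{remark}
Several ingredients come from other settings. The relation between entropy and displacement goes back to Varopoulos~\cite{Var} and Otto and Villani~\cite{OV}. Spectral gaps are used to obtain concentration in \cite{GM} and efficient approximation in compact groups in \cite{HRC}. The rescaling in Proposition~\ref{prop:balance} follows an idea of Barthe~\cite{Barthe} and Forster~\cite{Forster}. Section~\ref{sec:entropy} uses the integration by parts of Malliavin calculus and the matrix Chernoff method of \cite{AW}. Section~\ref{sec:examples} uses random generators as in \cite{AR}, and a counting argument in the spirit of \cite{Nielsen}.
\end{remark}

\begin{remark}
We do not know whether the logarithmic factor in Theorem~\ref{thm:upper} can be removed. Our method loses at least the number of values taken by $d$.
\end{remark}

\subsection*{Organization}
Section~\ref{sec:prelim} collects facts about the heat flow and reduces Theorem~\ref{thm:upper} to groups with trivial center. Section~\ref{sec:directions} studies the directions that can be reached with small displacement, and Section~\ref{sec:entropy} uses them to decrease the entropy. Section~\ref{sec:examples} constructs the metrics needed for Theorem~\ref{thm:groups}. Both theorems are proved in Section~\ref{sec:proofs}.

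\section{Preliminaries}\label{sec:prelim}

This section sets up the notation and records the analytic tools.

\begin{remark}
The following conventions are in force throughout.
\begin{itemize}
\item $C$ and $c$ are positive absolute constants, which may change from line to line.
\item $G$ is a compact connected Lie group and $M=G/K$ carries a $G$-invariant metric $g$. We write $o=eK$, $n=\dim M$, $m=\dim G$, and $\fg=\fk\oplus\fp$ with $\fp\equiv T_oM$.
\item $\mu_H$ is the Haar probability measure of a compact group $H$.
\item $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.
\item If $\fg$ is semisimple, $|\cdot|_0$ is the norm given by minus the Killing form. Then $\|\ad X\|\leq|X|_0$, and the associated bi-invariant metric has Ricci curvature $1/4$.
\end{itemize}
\end{remark}

\subsection{Displacement and the heat flow}
The \emph{displacement} of $a\in G$ is $\ell(a)=\dist(o,ao)$. It is subadditive, invariant under inversion, and zero on $K$. Orbits of a Killing field have constant speed, so $\ell(\exp tX)\leq|t|$ whenever $X\in\fp$ is a unit vector for $g$. By subdividing a minimizing geodesic, we see that for $\rho>0$ every element of $G$ is a product of $\lceil\diam(M)/\rho\rceil$ elements of displacement at most $\rho$.

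For a probability measure $\nu$ on $G$, we put $\ell(\nu)=\int\ell\,d\nu$. Averaging the triangle inequality gives
\begin{equation}\label{eq:mean}
\diam(M)\leq2\,\ell(\mu_G).
\end{equation}

We identify measures on $M$ with right $K$-invariant measures on $G$. The heat flow is then $\nu\mapsto\nu*p_t$, where $p_t$ is the bi-$K$-invariant probability measure given by the heat kernel at $o$. For any finite-dimensional orthogonal representation $\pi$ of $G$,
\begin{equation}\label{eq:gap}
\|\pi(p_t)-\pi(\mu_G)\|\leq e^{-t\lambda_1(M,g)}.
\end{equation}
Indeed, $p_t=p_t*\mu_K$, so it is enough to consider $K$-fixed vectors $v$. For these, we apply the $L^2$ decay of the heat flow to the function $aK\mapsto\pi(a)v$.

\subsection{Entropy}
Integrals over a compact manifold are taken with respect to its normalized volume. For a probability measure $\nu$ with density $f$, we write $\Ent(\nu)=\int f\log f$, and we set $\Ent(\nu)=\infty$ if there is no density. For smooth $f\geq0$, we write $I(f)=\int_{\{f>0\}}|\nabla f|^2/f$. Along the heat flow $f_t$, one has $\frac{d}{dt}\int f_t\log f_t=-I(f_t)$.

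\begin{lemma}\label{lem:transport}
Assume $\lambda_1(M,g)=1$. If $\nu$ is a probability measure on $M$ with finite entropy, then
\begin{align}
\ell(\nu*p_t)&\leq\ell(\nu)+\sqrt{t\,(\Ent(\nu)-\Ent(\nu*p_t))},\label{eq:transport}\\
\diam(M)&\leq2\,\ell(\nu)+C\,(\Ent(\nu)+1).\label{eq:finish}
\end{align}
\end{lemma}

\begin{proof}
The function $\ell$ is $1$-Lipschitz on $M$. Hence
\[
\frac{d}{ds}\int\ell f_s=-\int\langle\nabla\ell,\nabla f_s\rangle\leq\sqrt{I(f_s)},
\]
and \eqref{eq:transport} follows from the Cauchy--Schwarz inequality in $s$.

By the concentration theorem of Gromov and Milman~\cite{GM}, the function $\phi=c\,(\ell(\mu_G)-\ell)$ satisfies $\int e^\phi\leq C$. Jensen's inequality gives $\int\phi\,d\nu\leq\Ent(\nu)+\log\int e^\phi$. Together with \eqref{eq:mean}, this proves \eqref{eq:finish}.
\end{proof}

\begin{lemma}\label{lem:LS}
Let $F$ be a compact connected Riemannian manifold of dimension $k\geq1$, with non-negative Ricci curvature and diameter at most $R$. For every smooth probability density $f$ on $F$ and every $0<s\leq R^2$,
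\[
\int f\log f\leq s\,I(f)+k\log(2R^2/s).
\]
\end{lemma}

\begin{proof}
By Bochner's formula, $I(f_t)$ is non-increasing. Thus $\int f\log f\leq sI(f)+\log\sup q_s$, where $q_s$ is the heat kernel for the normalized volume. The Li--Yau Harnack inequality \cite{LY} gives $q_s(x,y)\leq2^{k/2}e^{1/4}q_{2s}(z,y)$ for $\dist(x,z)\leq\sqrt s$. We average over such $z$. By the Bishop--Gromov inequality they fill a volume of at least $(\sqrt s/R)^k$, so $q_s\leq e^{1/4}(2R^2/s)^{k/2}\leq(2R^2/s)^k$.
\end{proof}

\subsection{Removing the center}

\begin{lemma}\label{lem:reduction}
It suffices to prove Theorem~\ref{thm:upper} when $G$ acts effectively and is a product of simple groups with trivial center.
\end{lemma}

\begin{proof}
Write $M=G/K$, where $G$ is the identity component of the isometry group. For a closed normal subgroup $N$, we give $M/N=G/KN$ the quotient metric. Its displacement function is $\min_{z\in N}\ell(az)$. Unless $M/N$ is a point, $\lambda_1(M/N)\geq\lambda_1(M)$, because functions lift with the same Rayleigh quotient.

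Let $G'$ be the commutator subgroup of $G$ and let $Z$ be its center. Every $a\in G$ can be written as $a'z$ with $z\in G'$ and $\ell(a')\leq\diam(M/G')$. By Got\^o's theorem \cite{Goto}, every element of a compact connected semisimple group is a commutator, so $z=b_1b_2b_1^{-1}b_2^{-1}$. Multiplying $b_1$ and $b_2$ by elements of the center $Z$ of $G$, we may assume $\ell(b_j)\leq\diam(M/Z)$. Therefore
\[
\diam(M)\leq\diam(M/G')+4\diam(M/Z).
\]
The space $M/G'$ is a flat torus or a point, so \eqref{eq:Cheng} applies to it. The space $M/Z$ is homogeneous under $G/Z$, which is a product of simple groups with trivial center. The kernel of this action is a product of some of the factors, and we discard them. Finally, $M/Z$ is a point or has dimension between $2$ and $n$.
\end{proof}

\section{Directions of small displacement}\label{sec:directions}

In this section and the next we assume that $G=G_1\times\dots\times G_r$ is as in Lemma~\ref{lem:reduction} and that $\lambda_1(M,g)=1$. Our aim here is to find a family of one-parameter subgroups of small displacement, and to estimate how independent their directions are.

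\begin{notation}
We set
\[
D=\diam(M,g),\qquad L=n+D,\qquad\rho=L^{-7}.
\]
Since $L\geq2$, absolute constants can be absorbed into powers of $L$. For a non-empty set $S\subset\{1,\dots,r\}$, let $\fg_S=\bigoplus_{i\in S}\fg_i$ and $m_S=\dim\fg_S$. Let $k_S$ be the dimension of the projection of $\fk'=[\fk,\fk]$ to $\fg_S$.

Given an $\Ad(G)$-invariant inner product on $\fg$ and a symmetric operator $A$, we denote by $A_S$ the compression of $A$ to $\fg_S$, and by $\sigma_1(A)\geq\sigma_2(A)\geq\cdots$ the eigenvalues of $A$. We write $a\cdot A=\Ad(a)A\Ad(a)^{-1}$ and $\overline A=\int a\cdot A\,d\mu_G(a)$. By Schur's Lemma, $\overline A$ acts on $\fg_i$ by the scalar $\tr(A_{\{i\}})/\dim\fg_i$. Finally, $X\otimes X$ is the operator $Y\mapsto\langle Y,X\rangle X$.
\end{notation}

The isotropy representation embeds $\fk$ in $\mathfrak{so}(n)$. Hence $m\leq n^2$, and the center of $\fk$ has dimension at most $n$. It follows that
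\begin{equation}\label{eq:codim}
m_S\leq k_S+2n\qquad\text{for all }S.
\end{equation}

\subsection{Normalizing the simple factors}
The metric may move different factors at very different speeds. We compensate for this in the choice of the inner product.

\begin{lemma}\label{lem:normalize}
There are numbers $\omega_1,\dots,\omega_r\geq L^{-C}$ and a set $\mathcal X\subset\fg$ of at most $m$ vectors with the following properties. Every $X\in\mathcal X$ satisfies $\ell(\exp tX)\leq|t|$. Moreover, for the invariant norm $|X|^2=\sum_i\omega_i^{-2}|X_i|_0^2$ and the operator $E^\circ=\sum_{X\in\mathcal X}X\otimes X$, we have
\[
|X|\leq m^2\quad(X\in\mathcal X),\qquad\overline{E^\circ}\geq m^{-1}I,\qquad\sigma_{\max(k_S,1)}(E^\circ_S)\geq1\quad\text{for all }S.
\]
\end{lemma}

\begin{proof}
Take a $g$-orthonormal basis of $\fp$, and let $\omega_i'$ be the largest norm $|\cdot|_0$ of the $\fg_i$-component of one of its vectors. Put $\Omega=1+\max_i\omega'_i$. We set $\omega_i=\Omega$ if $k_{\{i\}}>0$, and $\omega_i=\omega_i'$ otherwise.

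In the second case, the projection $K_i$ of $K$ to $G_i$ has abelian Lie algebra, so it is a proper closed subgroup. By a theorem of Freedman, Kitaev and Lurie \cite{FKL}, the quotient of a compact connected centerless Lie group by a proper closed subgroup has diameter at least $c$, for the metric defined by the operator norm in the adjoint representation. The same then holds for $|\cdot|_0$. The surjection $M\to G_i/K_i$ is $\sqrt n\,\omega'_i$-Lipschitz, so $\omega_i\geq c/(D\sqrt n)\geq L^{-C}$.

For each simple ideal $\fs$ of $\fk'$, choose a basis that is orthonormal for minus the Killing form of $\fs$. Let $\mathcal X$ consist of these vectors multiplied by $\Omega$, together with the basis of $\fp$.

If $\fs$ projects non-trivially to $\fg_i$, then the Killing form of $\fg_i$ pulls back to $\gamma$ times that of $\fs$, with $1\leq\gamma\leq m^3$. The lower bound holds because $\fs$ is a subrepresentation of $\fg_i$. For the upper bound, evaluate both forms on a coroot of $\fs$, whose eigenvalues on $\fg_i$ are integers of absolute value less than $m$. Therefore every $X\in\mathcal X$ has $|X_i|^2\leq m^3$ for all $i$, and for each $i$ some $X\in\mathcal X$ has $|X_i|\geq1$. This proves the first two inequalities, and the third when $k_S=0$.

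Distinct simple ideals of $\fk'$ are orthogonal for every invariant bilinear form. Hence the vectors of $\mathcal X\cap\fk'$ project to $k_S$ orthogonal vectors of $\fg_S$ of norm at least $1$, and to zero otherwise. This gives the third inequality when $k_S>0$.
\end{proof}

From now on $\fg$ carries this inner product, and the factors are ordered so that $\omega_1\leq\dots\leq\omega_r$.

\subsection{Conjugating by elements of small displacement}
For $j\geq0$, consider the compact set
\[
\mathcal A_j=\{\Ad(h)X: X\in\mathcal X,\ \ell(h)\leq j\rho\}.
\]
Among the bases of its linear span that are contained in $\mathcal A_j$, choose one of maximal volume, call it $\mathcal B_j$, and put $E_j=\sum_{Z\in\mathcal B_j}Z\otimes Z$. By Cramer's rule, every $Z\in\mathcal A_j$ is a combination of $\mathcal B_j$ with coefficients in $[-1,1]$. Thus $Z\otimes Z\leq mE_j$, and consequently
\begin{equation}\label{eq:monotone}
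E^\circ\leq m^2E_j,\qquad h\cdot E_j\leq m^2E_{j'}\quad\text{if }j'\geq j\text{ and }\ell(h)\leq(j'-j)\rho .
\end{equation}
Also, $\|E_j\|\leq m^5$. We abbreviate $\mathcal B=\mathcal B_{2n}$ and $E=E_{2n}$.

\begin{proposition}\label{prop:escape}
For every $S$ and every integer $1\leq d\leq2n$, the operator $E_S$ has at least
\[
\min(m_S,k_S+d)\geq\frac{d}{2n}\,m_S
\]
eigenvalues that are at least $L^{-Cd}$. In particular, $E\geq L^{-Cn}I$.
\end{proposition}

\begin{proof}
The displayed inequality and the last assertion follow from \eqref{eq:codim}. We claim that
\begin{equation}\label{eq:recurrence}
\sigma_{p+1}((E_{j+1})_S)\geq L^{-C}\sigma_p((E_j)_S)\qquad\text{for }1\leq p<m_S .
\end{equation}
The proposition follows from this claim. Indeed, $\sigma_{\max(k_S,1)}((E_0)_S)\geq m^{-2}$ by Lemma~\ref{lem:normalize} and \eqref{eq:monotone}. We apply \eqref{eq:recurrence} at most $d$ times, and then pass to $E$ by \eqref{eq:monotone}.

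To prove the claim, write $s=\sigma_{p+1}((E_{j+1})_S)$ and $\sigma=\sigma_p((E_j)_S)$. We may assume $s<\sigma$. Let $P$ be the orthogonal projection of $\fg_S$ onto eigenvectors for the $p$ largest eigenvalues of $(E_j)_S$. Let $Q$ be the projection onto eigenvectors for the $m_S-p$ smallest eigenvalues of $(E_{j+1})_S$. If $\ell(h)\leq\rho$, then $\sigma\,h\cdot P\leq m^2(E_{j+1})_S$. Since $P$ and $I-Q$ have the same rank,
\[
\|h\cdot P-(I-Q)\|_2^2=2\tr(Q\;h\cdot P)\leq2m^3s/\sigma=:\varepsilon^2 .
\]
Using this for $h$ and for the identity, we get $\|h\cdot Q-Q\|_2\leq2\varepsilon$. Every element of $G$ is a product of at most $L^8$ such elements $h$, so $\|\overline Q-Q\|_2\leq2L^8\varepsilon$. As $Q\neq0$, Lemma~\ref{lem:normalize} and \eqref{eq:monotone} yield
\[
m^{-1}\leq\tr(Q\,\overline{E^\circ_S})=\tr(\overline Q\,E^\circ_S)\leq\tr(QE^\circ_S)+L^C\varepsilon\leq m^3s+L^C\varepsilon .
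\]
Since $s<\sigma\leq m^5$, the right-hand side is at most $L^C\sqrt{s/\sigma}$. This proves \eqref{eq:recurrence}.
\end{proof}

\subsection{Balancing the factors}
The large eigenvectors of $E$ need not be evenly distributed among the simple factors. A further rescaling achieves this.

\begin{proposition}\label{prop:balance}
Let $1\leq d\leq2n$ be an integer and let $\beta=d/(8n)$. There are a symmetric operator $U$ commuting with $\Ad(G)$ and a symmetric operator $\Pi$ such that
\[
0\leq U\leq(Cd\log n\log L)\,I,\qquad0\leq\Pi\leq I,\qquad\Pi\leq e^{U/2}Ee^{U/2},\qquad\overline\Pi\geq\beta I .
\]
\end{proposition}

\begin{proof}
Let $\varepsilon=L^{-Cd}$ be the bound in Proposition~\ref{prop:escape}. Define $\gamma$ by $e^\gamma\varepsilon=4m^5$, and put $k_0=\lceil\log_2m\rceil$ and $R=(k_0+1)\gamma$. Then $R\leq Cd\log n\log L$.

For $u\in[0,R]^r$, let $U$ act on $\fg_i$ by $u_i$, and set
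\[
A=e^{U/2}Ee^{U/2},\qquad\Pi=A(I+A)^{-1}.
\]
Choose $u$ minimizing $\log\det(I+A)-\beta\tr U$. The derivative of this function with respect to $u_i$ is $\tr\Pi_{\{i\}}-\beta\dim\fg_i$. It is non-positive if $u_i>0$, and non-negative if $u_i<R$. It therefore suffices to prove that $u_i<R$ for all $i$.

Let $S_k=\{i:u_i>k\gamma\}$ for $k\geq0$. Suppose that $S'=S_{k+1}$ is non-empty, and write $S=S_k$. By the above, $\tr\Pi_S\leq\beta m_S$.

The operator $B=A/(2m^5e^{k\gamma})$ satisfies $B\leq A$, and its compression to $\fg_S^\perp$ is at most $\frac12I$. For $x\in\fg_S$ and $y\in\fg_S^\perp$,
\[
\langle B(x+y),x+y\rangle\geq\tfrac12\langle Bx,x\rangle-\langle By,y\rangle .
\]
Hence $I+A\geq(I+\frac12B_S)\oplus\frac12I$. Taking inverses, we obtain
\[
\tr\Pi_S\geq\sum_j\frac{\sigma_j(B_S)}{2+\sigma_j(B_S)} .
\]
By Proposition~\ref{prop:escape} and the min-max principle, $B_{S'}$ has at least $4\beta m_{S'}$ eigenvalues that are at least $e^\gamma\varepsilon/(2m^5)=2$. By interlacing, the same holds for $B_S$. Thus $\tr\Pi_S\geq2\beta m_{S'}$, and so $m_{S'}\leq m_S/2$.

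Each factor has dimension at least $3$, so $S_{k_0}$ is empty. This means that $u_i\leq k_0\gamma<R$ for all $i$.
\end{proof}

\section{Entropy estimates}\label{sec:entropy}

We keep the assumptions of Section~\ref{sec:directions}. We first split the entropy according to the simple factors. We then decrease each part by random motions along the vectors of $\mathcal B$.

\subsection{Smoothing one factor}
For $0\leq i\leq r$, let $H_i=G_{i+1}\times\dots\times G_r$ and $M_i=G/KH_i$. The fibers of $M_i\to M_{i-1}$ are the $G_i$-orbits. Their dimensions $n_i$ add up to $n$.

For a probability measure $\nu$ on $G$, let $\Ent_i(\nu)$ be the relative entropy of $\nu*\mu_{H_i}$ with respect to $\nu*\mu_{H_{i-1}}$. The chain rule gives
\begin{equation}\label{eq:chain}
\Ent(\nu)=\sum_{i=1}^r\Ent_i(\nu).
\end{equation}
Relative entropy is jointly convex and each $H_i$ is normal. Hence $\Ent_i$ is convex and invariant under left and right translations. In particular, it does not increase under convolution on either side.

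Fix a smooth function $\psi$ supported in $[-1,1]$ with $\int\psi^2=1$. For an ordered family $\mathcal Y=(Y_1,\dots,Y_p)$ in $\fg$ and $a>0$, let $\eta(\mathcal Y,a)$ be the law of
\[
\Phi(\theta)=\exp(\theta_1Y_1)\cdots\exp(\theta_pY_p),
\]
where the variables $\theta_j/a$ are independent with density $\psi^2$.

\begin{lemma}\label{lem:patch}
For a sufficiently large absolute constant $C_1$, the following holds. Suppose that $p\leq L^{10}$, that $|Y_j|\leq L^4$ for all $j$, and that $\sum_jY_j\otimes Y_j\geq\kappa I$ with $0<\kappa\leq1$. Set
\begin{equation}\label{eq:amplitude}
a_i=\kappa L^{-C_1}\omega_i^{-1}.
\end{equation}
Then, for all probability measures $\alpha$ and $\alpha'$ on $G$,
\[
\Ent_i\big(\alpha*\eta(\mathcal Y,a_i)*\alpha'*\mu_K\big)\leq Cn_i\log(L/\kappa).
\]
\end{lemma}

\begin{proof}
If $n_i=0$, the left-hand side vanishes, so we assume $n_i\geq1$. We project all vectors and measures to $G/H_i=G_1\times\dots\times G_i$. The hypotheses on $\mathcal Y$ are preserved. By the ordering of the factors, we have $\|\ad Y\|\leq|Y|_0\leq\omega_i|Y|$ on the Lie algebra of this group.

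Write $Y_j(\theta)=(\partial_j\Phi)\Phi^{-1}$ and $\Gamma(\theta)=\sum_jY_j(\theta)\otimes Y_j(\theta)$. The vector $Y_j(\theta)$ is conjugate to $Y_j$. Its derivative $\partial_kY_j(\theta)$ is $[Y_k(\theta),Y_j(\theta)]$ for $k<j$, and zero otherwise. Hence
\[
|\partial_kY_j(\theta)|\leq\omega_iL^8,\qquad\|\partial_k\Gamma(\theta)\|\leq2\omega_iL^{22}.
\]
For $C_1\geq35$, it follows that $\Gamma(\theta)\geq\frac\kappa2I$ on the cube $[-a_i,a_i]^p$. So $\Phi$ is a submersion there, and the law of $\Phi(\theta)$ has a smooth density $f$.

Let $\xi\in\fg_i$ with $|\xi|_0=1$, so that $|\xi|=\omega_i^{-1}$. Define a vector field $V$ on the cube by $V_j=\langle\Gamma(\theta)^{-1}\xi,Y_j(\theta)\rangle$. Then $d\Phi$ maps $V$ to the right-invariant vector field $\xi$, and
\[
|V_j|\leq L^C\kappa^{-1}\omega_i^{-1},\qquad|\partial_kV_j|\leq L^C\kappa^{-2}.
\]
Let $w$ be the density of $\theta$. It satisfies $\EE(\partial_j\log w)^2=Ca_i^{-2}$. Integration by parts shows that $\xi f/f$ is the conditional expectation of $\dv V+\sum_jV_j\,\partial_j\log w$ given $\Phi(\theta)$. By Jensen's inequality and \eqref{eq:amplitude}, $\int(\xi f)^2/f\leq L^C\kappa^{-4}$.

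We sum this over an orthonormal basis of $(\fg_i,|\cdot|_0)$. If $\nabla_i$ denotes the gradient along $G_i$, we get
\[
\int|\nabla_if|^2/f\leq A:=L^C\kappa^{-4}.
\]
The left-hand side is convex in $f$ and invariant under left and right translations. The same bound therefore holds for the density $F$ of the projection of $\alpha*\eta(\mathcal Y,a_i)*\alpha'*\mu_K$.

Now $F$ is a smooth function on $M_i$, and the quantity to be estimated is $\int F\log(F/\widetilde F)$, where $\widetilde F$ is the average of $F$ over $G_i$-orbits. We give each orbit the normal homogeneous metric induced by $|\cdot|_0$. It has non-negative curvature and dimension $n_i$. Its diameter is at most $2\pi\sqrt m$, by Myers' theorem for $G_i$. We apply Lemma~\ref{lem:LS} to $F/\widetilde F$ on each orbit with $s=1/A$, multiply by $\widetilde F$, and integrate over $M_{i-1}$. The result is at most $1+n_i\log(8\pi^2mA)$, as required.
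\end{proof}

We fix $C_1$ so large that also $a_i\leq\rho$ for all $i$ and all $\kappa\leq1$. This is possible because $\omega_i\geq L^{-C}$. Order $\mathcal B$ arbitrarily and set
\[
\eta_\kappa=\eta(\mathcal B,a_1)*\dots*\eta(\mathcal B,a_r)*\mu_K .
\]
If $Z=\Ad(h)X\in\mathcal B$ and $|\theta|\leq\rho$, then $\ell(\exp\theta Z)\leq2\ell(h)+|\theta|\leq5n\rho$. Since $rm\leq n^4$, we obtain
\begin{equation}\label{eq:cheap}
\ell\leq5n^5\rho\leq5n^{-2}\qquad\text{on the support of }\eta_\kappa .
\end{equation}

\subsection{Alternating with the heat flow}
The next result is the main step of the proof.

\begin{proposition}\label{prop:pass}
Let $1\leq d\leq2n$ be an integer, and let $\nu$ be a probability measure on $M$ with finite entropy. There is a probability measure $\nu'$ on $M$ such that
\begin{align}
\Ent(\nu')&\leq\tfrac14\Ent(\nu)+Cnd\log n\log L,\label{eq:pass-ent}\\
\ell(\nu')&\leq\ell(\nu)+C+C\log n\,\sqrt{\tfrac nd\Ent(\nu)}.\label{eq:pass-len}
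\end{align}
\end{proposition}

\begin{proof}
Take $\beta$, $U$ and $\Pi$ from Proposition~\ref{prop:balance}, and set
\[
\kappa=e^{-\|U\|},\qquad\tau=\log(16n^2),\qquad q=\lceil4\beta^{-1}\log(12m)\rceil .
\]
Note that $q\leq C\frac nd\log n$ and $q\leq64n^2$. We define
\[
\nu'=\nu*(p_\tau*\eta_\kappa)^{*q}.
\]

We begin with \eqref{eq:pass-len}. By \eqref{eq:cheap}, the $q$ convolutions with $\eta_\kappa$ increase $\ell$ by at most $C$ in total. They do not increase the entropy. Hence the amounts $\Delta_1,\dots,\Delta_q$ of entropy lost in the $q$ heat steps add up to at most $\Ent(\nu)$. By \eqref{eq:transport}, these steps increase $\ell$ by at most
\[
\sum_j\sqrt{\tau\Delta_j}\leq\sqrt{q\tau\Ent(\nu)}.
\]
This proves \eqref{eq:pass-len}.

To prove \eqref{eq:pass-ent}, we fix $i$. Realize $(p_\tau*\eta_\kappa)^{*q}$ as the law of a product of independent random elements, arranged in $q$ rounds. We condition on all these elements except the $q$ that have law $\eta(\mathcal B,a_i)$. Let $b_j$ be the ordered product of the conditioned elements that precede the $j$-th exceptional one, and let $b$ be the product of all conditioned elements. Moving the conditioned elements to the right, we find
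\begin{equation}\label{eq:mixture}
\nu'=\EE\big[\nu*\eta(\mathcal Y,a_i)*\delta_b*\mu_K\big],\qquad\mathcal Y=(\Ad(b_j)Z)_{1\leq j\leq q,\ Z\in\mathcal B}.
\end{equation}
The family $\mathcal Y$ has at most $qm\leq L^{10}$ members, each of norm at most $L^4$.

We have $b_j=x_jy_jz_j$. Here $x_j$ depends only on the earlier rounds, $y_j$ has law $p_\tau$, $z_j$ comes from the $j$-th round, and the three are independent. We apply \eqref{eq:gap} to the action of $G$ on symmetric operators. Since $\|\Pi\|_2\leq n$ and $ne^{-\tau}\leq\beta/2$, this gives
\[
\EE[\,b_j\cdot\Pi\mid\text{earlier rounds}\,]\geq\overline\Pi-ne^{-\tau}I\geq\tfrac\beta2I .
\]
Put $A_j=\sum_{l\leq j}b_l\cdot\Pi$. Recall the Golden--Thompson inequality $\tr e^{A+B}\leq\tr(e^Ae^B)$ for symmetric operators, and that $e^{-x}\leq1-x/2$ on $[0,1]$. They imply
\[
\EE\tr e^{-A_j}\leq\EE\tr\big(e^{-A_{j-1}}(I-\tfrac12\,b_j\cdot\Pi)\big)\leq(1-\tfrac\beta4)\,\EE\tr e^{-A_{j-1}} .
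\]
Thus $\EE\tr e^{-A_q}\leq me^{-\beta q/4}\leq\frac1{12}$. By Markov's inequality, $A_q\geq I$ with probability at least $3/4$.

On this event, since $U$ commutes with $\Ad(G)$,
\[
\sum_{Y\in\mathcal Y}Y\otimes Y=\sum_jb_j\cdot E\geq e^{-U/2}A_qe^{-U/2}\geq\kappa I .
\]
By Lemma~\ref{lem:patch}, the measure in brackets in \eqref{eq:mixture} then has $\Ent_i\leq Cn_i\log(L/\kappa)$. On the complementary event it has $\Ent_i\leq\Ent_i(\nu)$. By convexity,
\[
\Ent_i(\nu')\leq\tfrac14\Ent_i(\nu)+Cn_id\log n\log L .
\]
Summing over $i$ and using \eqref{eq:chain}, we obtain \eqref{eq:pass-ent}.
\end{proof}

\section{Metrics with large diameter and large first eigenvalue}\label{sec:examples}

In this section $G$ is any compact connected semisimple Lie group, $K$ is trivial, and $n=\dim G$ is larger than a suitable absolute constant. We construct a metric in which only about $\log n$ directions are short. These directions are enough to make $\lambda_1$ large in all representations, and they are too few to make the diameter small.

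For a non-trivial irreducible unitary representation $\pi$, let $c_\pi$ be the scalar $-\sum_a\pi(e_a)^2$, where $\{e_a\}$ is an orthonormal basis for $|\cdot|_0$. Lichnerowicz's inequality gives $c_\pi\geq1/4$. We write $\tr_\pi$ for the trace divided by $\dim\pi$.

\subsection{Eigenvalue estimate}

\begin{lemma}\label{lem:vector}
There is $X_0\in\fg$ with $|X_0|_0^2\leq n$ and $\|\ad X_0\|\leq C\sqrt{\log n}$ such that, for every non-trivial irreducible $\pi$,
\[
-\tr_\pi\pi(X_0)^2\geq\tfrac23c_\pi,\qquad\tr_\pi\pi(X_0)^4\leq3c_\pi^2 .
\]
\end{lemma}

\begin{proof}
Let $\xi$ be a standard Gaussian vector in $(\fg,|\cdot|_0)$, let $\xi^+$ be its conjugate in a fixed closed Weyl chamber, and set $X_0=\EE\,\xi^+$. By convexity, $N(X_0)\leq\EE N(\xi)$ for every $\Ad(G)$-invariant seminorm $N$. This gives $|X_0|_0^2\leq n$. Since $\sum_a(\ad e_a)^2=-I$, the bound for matrix Gaussian series \cite[Thm.~4.1.1]{Tropp} gives $\EE\|\ad\xi\|\leq\sqrt{2\log(2n)}$.

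The function $Y\mapsto(\tr_\pi\pi(Y)^4)^{1/4}$ is also an invariant seminorm. By Wick's formula, $\EE\tr_\pi\pi(\xi)^4$ is a sum over three pairings. Two of them equal $c_\pi^2$, and the third is at most $c_\pi^2$ by the Cauchy--Schwarz inequality. This proves the last inequality.

Let $\fg_i$ be a simple ideal. The $\fg_i$-component of $\xi^+$ has density proportional to $e^{-|H|_0^2/2}\prod_{\alpha>0}|\alpha(H)|^2$ on a convex chamber, and the product is log-concave there. By the Brascamp--Lieb variance inequality \cite{BL}, its covariance is at most the identity. Hence
\[
|(X_0)_i|_0^2\geq\dim\fg_i-\operatorname{rank}\fg_i\geq\tfrac23\dim\fg_i=\tfrac23\,\EE|\xi_i|_0^2 .
\]
The invariant quadratic form $-\tr_\pi\pi(Y)^2$ is a non-negative combination of the forms $|Y_i|_0^2$, and its expectation at $Y=\xi$ is $c_\pi$. This proves the remaining inequality.
\end{proof}

\begin{proposition}\label{prop:generators}
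There are $X_0,\dots,X_k\in\fg$, with $1\leq k\leq C\log n$ and $\|\ad X_j\|\leq C\sqrt{\log n}$, such that
\[
\sum_{j=0}^k|\pi(X_j)v|^2\geq\frac{c}{\log^2n}
\]
for every non-trivial irreducible $\pi$ and every unit vector $v$.
\end{proposition}

\begin{proof}
Take $X_0$ from Lemma~\ref{lem:vector}. Let $\varpi$ be the representation of $G$ on $\fg^{\otimes2}\oplus\fg^{\otimes4}$, whose dimension is at most $2n^4$. We apply the matrix Bernstein inequality \cite[Thm.~6.1.1]{Tropp} to $k=\lceil C\log n\rceil$ independent Haar-distributed elements. It shows that there are $h_1,\dots,h_k\in G$ with
\[
\Big\|\frac1k\sum_{j=1}^k\varpi(h_j)-\varpi(\mu_G)\Big\|\leq\frac12 .
\]
Write $h_j=\exp X_j$ with $X_j$ conjugate to a point of the fundamental alcove, so that $\|\ad X_j\|\leq2\pi$.

Let $w$ be a product of $s=\lceil\log_2(6n^2)\rceil$ elements chosen independently and uniformly from $h_1,\dots,h_k$, and put $Y=\Ad(w)X_0$. For $p=2,4$, the tensor $\EE\,Y^{\otimes p}$ lies within $2^{-s}n^2\leq1/6$ of the $G$-average of $X_0^{\otimes p}$. The linear functional
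\[
Y_1\otimes\dots\otimes Y_p\longmapsto\langle\pi(Y_1)\cdots\pi(Y_p)v,v\rangle
\]
has norm at most $c_\pi^{p/2}$, because $\sum|\pi(e_{a_1})\cdots\pi(e_{a_p})v|^2=c_\pi^p$. By Schur's Lemma, its value on that $G$-average is $\tr_\pi\pi(X_0)^p$. Lemma~\ref{lem:vector} therefore gives
\[
\EE|\pi(Y)v|^2\geq\tfrac12c_\pi,\qquad\EE|\pi(Y)^2v|^2\leq4c_\pi^2 .
\]

Take $t=c_\pi^{-1/2}\leq2$. Since $|e^{ix}-1|^2\geq x^2-x^4/12$ for real $x$, the spectral theorem yields
\[
\EE|\pi(\exp tY)v-v|^2\geq\tfrac12-\tfrac13=\tfrac16 .
\]
On the other hand, $\exp tY=w\exp(tX_0)w^{-1}$, so the triangle inequality gives
\[
|\pi(\exp tY)v-v|\leq(2s+2)\max_j|\pi(X_j)v| .
\]
The proposition follows.
\end{proof}

Let $g$ be the left-invariant metric whose dual inner product is
\[
\sum_{j=0}^kX_j\otimes X_j+n^{-4}\sum_ae_a\otimes e_a .
\]
Its Laplacian is $-\sum_jX_j^2-n^{-4}\sum_ae_a^2$. By the Peter--Weyl theorem and Proposition~\ref{prop:generators},
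\begin{equation}\label{eq:example-gap}
\lambda_1(G,g)\geq c/\log^2n .
\end{equation}

\subsection{Diameter estimate}

\begin{proposition}\label{prop:example-diam}
With $h=\sqrt{\log n\log\log n}$, we have $\diam(G,g)\geq ne^{-Ch}$.
\end{proposition}

\begin{proof}
We may assume that $D=\diam(G,g)$ is at most $n$. Every $a\in G$ is the endpoint of a curve on $[0,D]$ that starts at the identity and has left logarithmic derivative
\[
\sum_ju_j(t)X_j+n^{-2}Y(t),\qquad|u_j(t)|\leq1,\quad|Y(t)|_0\leq1 .
\]
Let $O(t)$ solve $O'=O\sum_ju_j\ad X_j$ with $O(0)=I$. These operators are orthogonal, so Duhamel's formula gives $\|\Ad(a)-O(D)\|\leq1/n$.

Put $b=\max_j\|\ad X_j\|$ and $p=\lceil3h^{-1}\log n\rceil$. We divide $[0,D]$ into $Q=\lceil(k+1)be^hD\rceil$ equal intervals, and expand the propagator on each interval in iterated integrals. The term of order $l$ has norm at most $e^{-hl}$, so the terms of order at least $p$ contribute at most $2n^{-3}$. The other terms form a linear combination of at most $P=(k+1)^p$ fixed words in the contractions $b^{-1}\ad X_j$, with coefficients in $[-1,1]$. Our choices give
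\[
P\leq e^{Ch},\qquad Q\leq(1+D)e^{Ch}.
\]
In particular, $P\leq n$ and $Q\leq n^2/6$ for large $n$.

Round all these coefficients to multiples of $n^{-4}$. If $a$ and $a'$ produce the same rounded coefficients, their propagators differ by at most $6n^{-3}$ on each interval. Hence $\|\Ad(a)-\Ad(a')\|\leq3/n$. Thus $\Ad(G)$ is covered by $(2n^4+1)^{PQ}$ sets of diameter at most $3/n$.

By comparing volumes, the ball $\{Y\in\fg:\|\ad Y\|\leq1/4\}$ contains $2^n$ points at mutual distance at least $1/8$ in this norm. On this ball, the exponential series gives
\[
\|e^{\ad Y}-e^{\ad Y'}\|\geq(2-e^{1/4})\|\ad Y-\ad Y'\| .
\]
So $\Ad(G)$ contains $2^n$ points at mutual distance at least $1/16$. We conclude that $n\log2\leq PQ\log(2n^4+1)$, which gives the assertion.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

We first iterate Proposition~\ref{prop:pass} to obtain the upper bound. We then extend the examples of Section~\ref{sec:examples} to arbitrary compact groups.

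\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:reduction} and scaling, we may work in the setting of Sections~\ref{sec:directions} and~\ref{sec:entropy}. We must show that $D\leq Cn\log^3n$.

By Proposition~\ref{prop:escape}, $E\geq\kappa I$ with $\kappa=L^{-Cn}$. Let $\nu_0=\eta_\kappa$. Lemma~\ref{lem:patch} with $\mathcal Y=\mathcal B$, together with \eqref{eq:chain} and \eqref{eq:cheap}, gives
\[
\Ent(\nu_0)\leq Cn^2\log L,\qquad\ell(\nu_0)\leq C .
\]
Let $J=\lfloor\log_2(2n)\rfloor$ and $d_j=2^{J-j}$, so that $n<d_0\leq2n$ and $d_J=1$. For $1\leq j\leq J$, we obtain $\nu_j$ from $\nu_{j-1}$ by Proposition~\ref{prop:pass} with $d=d_j$. Since $d_{j-1}=2d_j$, induction on \eqref{eq:pass-ent} shows that
\[
\Ent(\nu_j)\leq C_2\,nd_j\log n\log L\qquad(0\leq j\leq J)
\]
for a sufficiently large absolute constant $C_2$. By \eqref{eq:pass-len}, each step increases $\ell$ by at most $Cn(\log n)^{3/2}(\log L)^{1/2}$. There are at most $C\log n$ steps. Applying \eqref{eq:finish} to $\nu_J$, we arrive at
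\begin{equation}\label{eq:bootstrap}
D\leq Cn(\log n)^{5/2}(\log L)^{1/2}+Cn\log n\log L .
\end{equation}

Since $L=n+D$ is finite, \eqref{eq:bootstrap} implies $L\leq Cn^2\log L$, and hence $\log L\leq C\log n$. Substituting this in \eqref{eq:bootstrap} gives $D\leq Cn\log^3n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
The upper bound is a case of Theorem~\ref{thm:upper}. For the lower bound we may assume that $n$ is large, since $\Theta(G)\geq\pi^2/4$ by Li's inequality. If $G$ is semisimple, it follows from \eqref{eq:example-gap} and Proposition~\ref{prop:example-diam}.

For a torus we use the classical example. Let $R$ be the radius of the ball of volume $1$ in $\R^n$, so that $R^2\geq n/(2\pi e)$. By the Minkowski--Hlawka theorem \cite[Ch.~VI]{Cassels}, there is a lattice $\Lambda$ of covolume $1$ whose dual has no non-zero vector shorter than $R$. The torus $\R^n/\Lambda$ has $\lambda_1\geq4\pi^2R^2$, and its diameter is at least $R$ because its volume is $1$. Hence $\Theta(G)\geq n^2/e^2$.

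In general, let $Z^0$ be the identity component of the center of $G$. One of the semisimple group $G/Z^0$ and the torus $G/[G,G]$ has dimension at least $n/2$. By \cite[Thm.~1.3]{La-hom}, if $N$ is a closed connected subgroup of $G$, then every $G$-invariant metric on $G/N$ satisfies $\lambda_1\diam^2\leq\Theta(G)$. Therefore
\[
\Theta(G)\geq\max\{\Theta(G/Z^0),\Theta(G/[G,G])\},
\]
where a trivial quotient is omitted. The two previous cases complete the proof.
\end{proof}

\begin{remark}
Theorem~\ref{thm:upper} also holds, with the same constant, for the $G$-invariant bracket-generating sub-Riemannian structures studied in \cite{La-hom}. To see this, extend such a structure by an invariant metric on a complement of the distribution, and let the scale of the complement tend to infinity. The first eigenvalues of these Riemannian metrics are at least that of the sub-Laplacian, and their distances increase to the sub-Riemannian distance.
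\end{remark}

\end{document}
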